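\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pm}{{\bf P}}
\newcommand{\Em}{{\bf E}}
\newcommand{\Tb}{\mathcal T}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}

\begin{document}
\title{Annealed and quenched invariance principles for non-reversible random walks in random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dimensions in which an annealed invariance principle without centering forces a quenched one, for random walks in random environments that need not be reversible. On $\Z^2$ it does: if the annealed law of the rescaled walk converges to a non-degenerate Brownian motion, then the quenched law converges in probability to the same limit. For nearest-neighbor walks, nothing is assumed about the law of the environment. Bounded jumps are allowed if the environment is uniformly elliptic, or i.i.d.\ with irreducible mean. On $\Z^d$ with $d\geq3$ the implication fails. We construct a stationary, ergodic, uniformly elliptic environment in which the annealed law converges to Brownian motion, while the quenched law concentrates near individual paths.

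\medskip
\noindent{\it Keywords:} random walk, random environment, invariance principle, annealed law, quenched law, bounded jumps
\end{abstract}

\section{Introduction}

In 1989, De Masi, Ferrari, Goldstein and Wick \cite{DFGW} proved an invariance principle for random walks among random conductances in which the quenched law of the rescaled walk converges in probability. For any random walk in a random environment (RWRE), a statement of this kind implies that the annealed law converges. Does the converse hold, or can the Brownian fluctuations come from averaging over the environment alone? Barlow, Burdzy and Tim\'ar \cite{BBT1} proved the converse for continuous-time walks among stationary ergodic conductances, which are reversible. They also showed that convergence in probability cannot in general be improved to almost sure convergence, even in the plane \cite{BBT1,BBT2}.

Without reversibility, the passage from annealed to quenched has been carried out for ballistic walks in i.i.d.\ environments. Building on Bolthausen and Sznitman \cite{BS}, Berger and Zeitouni \cite{BZ} and Rassoul-Agha and Sepp\"al\"ainen \cite{RS} did so in dimensions $d\geq2$, under moment assumptions on regeneration times. These times are not available for walks with zero velocity, and in general no invariant density is known for the environment seen from the walker. Ram\'irez, Rolla, Sabot and Weng \cite{RRSW} recently showed that an annealed central limit theorem without centering has consequences for the quenched large deviation rate function. To our knowledge, however, it has remained open whether the annealed scaling limit of such a walk determines the quenched one.

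We answer this question for stationary ergodic environments in every dimension. In the plane the answer is yes, and for nearest-neighbor walks the proof needs no stationarity, independence or ellipticity. In dimensions $d\geq3$ the answer is no, even under uniform ellipticity. Our counterexample is not i.i.d., and we do not decide the i.i.d.\ case for $d\geq3$.

After setting up notation, we prove the planar result in Section \ref{sec:plane}. Section \ref{sec:example} contains the counterexample.

\subsection{Model}

An {\em environment} is a stochastic matrix $\omega=(\omega(x,y))_{x,y\in\Z^d}$. The {\em quenched} law $P_\omega^x$ is the law of the Markov chain $(X_k)_{k\geq0}$ with transition matrix $\omega$ and $X_0=x$. If $\omega$ has law $\Pm$, the {\em annealed} law $P^x$ is the joint law of the environment and the walk. The corresponding expectations are $E_\omega^x$, $\Em$ and $E^x$. We write $|\cdot|$ for the Euclidean norm.

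Let $D_n$ be deterministic invertible $d\times d$ matrices tending to zero, the usual choice being $n^{-1/2}$ times the identity. Interpolate the walk linearly between integer times and set
$$W_n(t):=D_nX_{nt},\qquad t\geq0.$$
This is a random element of $\mathcal C=C([0,\infty),\R^d)$, which carries the topology of locally uniform convergence. Let $B$ be a Brownian motion started at $0$, with no drift and with a deterministic invertible covariance matrix. We say that
\begin{itemize}
\item the {\em annealed invariance principle} holds if $E^0[F(W_n)]\to E[F(B)]$ for every bounded continuous $F:\mathcal C\to\R$;
\item the {\em quenched invariance principle holds in probability} if $E_\omega^0[F(W_n)]\to E[F(B)]$ in $\Pm$-probability for every such $F$.
\end{itemize}

Our planar result holds under any one of the following conditions.
\begin{enumerate}[({A}1)]
\item Almost surely, $\omega(x,y)=0$ whenever $|x-y|>1$.
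\item There are $R\geq1$ and $\kappa>0$ such that almost surely $\omega(x,y)=0$ whenever $|x-y|>R$, and $\omega(x,y)\geq\kappa$ whenever $|x-y|=1$.
\item There is $R\geq1$ such that almost surely $\omega(x,y)=0$ whenever $|x-y|>R$. The vectors $\omega(x,x+\cdot)$ are i.i.d., and the matrix $\Em[\omega(x,y)]$ is irreducible.
\end{enumerate}
Condition (A3) allows for environments that are not uniformly elliptic, such as Dirichlet environments with bounded jumps.

\section{The Equivalence in Dimension 2}\label{sec:plane}

\begin{thm}\label{thm:plane}
Let $d=2$, and assume one of (A1), (A2), (A3). Then the annealed invariance principle holds if and only if the quenched invariance principle holds in probability.
\end{thm}

We first describe the idea. A recurrent Markov chain reveals its transition probabilities along a single trajectory, since each return to the starting point begins a new sample of the same chain. This is the mechanism behind the de Finetti theorem of Diaconis and Freedman \cite{DF}. We cannot use it directly. Our walk is not known to be recurrent, and a scaling limit carries no information about visits to a single site.

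We therefore replace the starting point with a short initial stretch of the trajectory. A martingale estimate lets us choose the stretch so that the quenched expectation of a given functional is nearly the same from all of its sites. Planar Brownian motion crosses the stretch again and again, and each crossing forces the walk to land on it. Now average the functional over the pieces of trajectory that follow these landings. Under the quenched law, the average is close to the quenched expectation. It is also, asymptotically, a function of the limiting Brownian path, so it is close to the Brownian expectation. The two expectations must then be close to each other.

Zerner and Merkl \cite{ZM} and Zerner \cite{Z} combined planar crossings with a bounded martingale to prove the directional 0--1 law. Under (A3), paths can cross without sharing a site, and there is no uniform lower bound on transition probabilities. In that case we use a stopping time argument of Slonim \cite{Slonim} to turn near misses into meetings.

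\begin{proof}[Proof of Theorem \ref{thm:plane}]
The quenched statement implies the annealed one by bounded convergence. We assume the annealed invariance principle and prove the converse in four steps.

\medskip
\noindent{\em Step 1: Preliminaries.}

It suffices to consider continuous $F$ with $|F|\leq1$ that depend only on the path up to some time $T$. Indeed, countably many such functions determine weak convergence on $\mathcal C$, and convergence in probability can be checked through almost surely convergent subsequences. Fix such an $F$ and define
$$g_n(x):=E_\omega^x[F(W_n)]\quad(x\in\Z^2),\qquad g(z):=E[F(z+B)]\quad(z\in\R^2).$$
We will show that $\Em|g_n(0)-g(0)|\to0$.

Let $\theta_t$ be the time shift on $\mathcal C$, so that $(\theta_tw)(s)=w(t+s)$. Fix $\varepsilon>0$ and an integer $N\geq\varepsilon^{-2}$. For $\delta>0$, the function
$$\Delta(w):=\sup_{t\leq\delta}|F(\theta_tw)-F(w)|$$
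is bounded and continuous, and it tends to zero pointwise as $\delta\to0$. Since $g$ is continuous, we may fix $\delta$ so that
\begin{equation}\label{eq:delta}
E[\Delta(B)^2]\leq\varepsilon^2,\qquad E\Big[\sup_{t\leq\delta}|g(B_t)-g(0)|\Big]\leq\varepsilon .
\end{equation}

\medskip
\noindent{\em Step 2: A stretch on which $g_n$ is nearly constant.}

Consider the quenched martingale
$$M_k:=E_\omega^0[F(W_n)\mid X_0,\ldots,X_k].$$
It starts at $g_n(0)$ and is bounded by $1$. Divide $[0,\delta]$ into $N$ equal intervals. Martingale increments are orthogonal, so for each $n$ one of these intervals $[t_1,t_2]$ satisfies
$$E^0\big[(M_{k_2}-M_{k_1})^2\big]\leq1/N\leq\varepsilon^2,\qquad\text{where }k_i:=\lfloor nt_i\rfloor.$$
By splitting the integers $n$ into $N$ subsequences, we may assume that the interval does not depend on $n$. Doob's inequality gives
$$E^0\Big[\max_{k_1\leq k\leq k_2}|M_k-M_{k_1}|\Big]\leq2\varepsilon.$$

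By the Markov property, $g_n(X_k)=E_\omega^0[F(\theta_{k/n}W_n)\mid X_0,\ldots,X_k]$. Hence for $k\leq n\delta$,
$$|g_n(X_k)-M_k|\leq E_\omega^0[\Delta(W_n)\mid X_0,\ldots,X_k].$$
By Doob's inequality, \eqref{eq:delta} and the annealed invariance principle, the maximum over $k$ of the right side has annealed expectation at most $2\varepsilon+o(1)$. Writing $S_n:=\{X_k:k_1\leq k\leq k_2\}$, we obtain
\begin{equation}\label{eq:flat}
E^0\Big[\max_{y\in S_n}|g_n(y)-M_{k_1}|\Big]\leq4\varepsilon+o(1).
\end{equation}

\medskip
\noindent{\em Step 3: Returns to the stretch.}

Let $S:=B([t_1,t_2])$. For $u>t_2$, define
$$\tau_n(u):=\inf\{k\geq nu:X_k\in S_n\},\qquad\tau(u):=\inf\{t\geq u:B_t\in S\}.$$
By Skorokhod's representation theorem, we can put the paths $W_n$, each with its annealed law, on one probability space with $B$ so that $W_n\to B$ almost surely. Each $W_n$ determines a copy of the walk, and hence determines $\tau_n(u)$.

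\begin{claim}\label{claim:return}
On this space, $\tau_n(u)/n\to\tau(u)$ in probability.
\end{claim}

Write $\tau_n$ and $\tau$ for these times, and fix $\eta>0$. The set $B([u,\tau-\eta])$ is at positive distance from $S$, so almost surely $\tau_n/n\geq\tau-\eta$ for large $n$.

For the upper bound, fix an integer $m$. Lemma \ref{lem:BM} provides $m$ concentric annuli around $B_\tau$, with disjoint closures, that have the following properties.
\begin{itemize}
\item Some point of $S$ lies outside the closed disc bounded by the outermost circle, and this disc is disjoint from $B([0,t_1]\cup[t_2,u])$.
\item For large $n$, each annulus contains a piece of $W_n((\tau,\tau+\eta))$ that separates its two boundary circles.
\end{itemize}
The curve $W_n([k_1/n,k_2/n])$ converges to $S$, which contains $B_\tau$. For large $n$ it therefore crosses all $m$ annuli and meets all $m$ separating pieces. At each meeting point, a jump made between times $k_1$ and $k_2$ and a jump made between times $nu$ and $n(\tau+\eta)+1$ intersect as line segments.

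Under (A1), two such segments share a lattice site. Thus $\tau_n\leq n(\tau+\eta)+1$ for large $n$, and the claim follows.

Now assume (A2) or (A3). Call a path {\em admissible} if each of its steps $(x,y)$ has $|x-y|=1$ in case (A2), or has $\Em[\omega(x,y)]>0$ in case (A3). Choose $K\geq1$ such that whenever $|x-y|\leq2R$, an admissible path of at most $K$ steps leads from $x$ to $y$.

Let $S^{(1)}$ consist of the sites of $S_n$ that are at distance more than $KR$ from $X_k$ for every $k<nu$ outside $[k_1,k_2]$. Given $S^{(j)}$, let $\alpha_j$ be the first time $k\geq nu$ at which an admissible path of at most $K$ steps leads from $X_k$ to $S^{(j)}$. Let $\gamma_j$ be a shortest such path, chosen by a fixed rule. Obtain $S^{(j+1)}$ from $S^{(j)}$ by deleting all sites within distance $2KR$ of the endpoint of $\gamma_j$. The $\alpha_j$ are stopping times, and they increase strictly as long as they are finite.

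There is a constant $c>0$ such that, given the walk up to time $\alpha_j$, it follows $\gamma_j$ as far as the first site of $\gamma_j$ in $S_n$ with annealed probability at least $c$. Under (A2), take $c=\kappa^K$. Under (A3) we argue as in \cite{Slonim}. Consider the sites of $\gamma_j$ that precede its first site in $S_n$. They are distinct, and none of them was visited before time $\alpha_j$, for three reasons:
\begin{itemize}
\item they are not in $S_n$;
\item they are within distance $KR$ of $S^{(1)}$, which excludes all other times before $nu$;
\item a visit during $[nu,\alpha_j)$ would contradict the minimality of $\alpha_j$.
\end{itemize}
Given the past of the walk, the transition vectors at these sites are thus independent and have their original law. We may take $c$ to be the $K$th power of the smallest positive value of $\Em[\omega(0,y)]$.

Using every $K$th one of the times $\alpha_j$, we get
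\begin{equation}\label{eq:attempts}
P^0(\alpha_m<\infty,\ \tau_n>\alpha_m+K)\leq(1-c)^{\lfloor m/K\rfloor}.
\end{equation}
On the other hand, the meeting points found above give $m$ sites of $S_n$, each of which is within distance $2R$ of the walk at some time in $[nu,n(\tau+\eta)+1]$. Since $D_n\to0$, for large $n$ these sites lie in $S^{(1)}$ and are more than $4KR$ apart. Each deletion removes at most one of them, so one of them lies in $S^{(m)}$. Therefore $\alpha_m\leq n(\tau+\eta)+1$ for large $n$. As $m$ and $\eta$ are arbitrary, \eqref{eq:attempts} proves Claim \ref{claim:return}.

\medskip
\noindent{\em Step 4: Computing one average in two ways.}

Each $\tau(u)$ is finite, so we can choose deterministic times $\delta<u_1<\cdots<u_{N+1}$ for which the event
$$A:=\{\tau(u_j)+T+1<u_{j+1}\text{ for all }j\leq N\}$$
has probability at least $1-\varepsilon$. Let $A_{n,j}:=\{\tau_n(u_j)/n+T+1<u_{j+1}\}$ and $A_n:=\bigcap_{j\leq N}A_{n,j}$. On $A_n$ and $A$ respectively, define
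$$V_n:=\frac1N\sum_{j=1}^NF\big(\theta_{\tau_n(u_j)/n}W_n\big),\qquad V:=\frac1N\sum_{j=1}^NF\big(\theta_{\tau(u_j)}B\big).$$

The random variable
$${\bf 1}_{A_{n,j}}\Big(F\big(\theta_{\tau_n(u_j)/n}W_n\big)-g_n\big(X_{\tau_n(u_j)}\big)\Big)$$
is bounded by $2$ and is determined by $\omega$ and the walk up to time $nu_{j+1}$. By the strong Markov property, it has mean zero given $\omega$ and the walk up to time $nu_j$. These $N$ variables are thus orthogonal, and their average has $L^2$ norm at most $2\varepsilon$. Since $X_{\tau_n(u_j)}\in S_n$, \eqref{eq:flat} yields
\begin{equation}\label{eq:first}
E^0\big[|M_{k_1}-V_n|;A_n\big]\leq6\varepsilon+o(1).
\end{equation}

The same orthogonality argument applies to $B$ and $g$. Together with \eqref{eq:delta}, it gives $E[|V-g(0)|;A]\leq3\varepsilon$. On the space of Step 3, Claim \ref{claim:return} shows that $A\setminus A_n$ has vanishing probability and that $V_n\to V$ in probability on $A$. Both $A_n$ and $V_n$ are functions of the walk alone, so
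\begin{equation}\label{eq:second}
P^0(A_n^c)\leq\varepsilon+o(1),\qquad E^0\big[|V_n-g(0)|;A_n\big]\leq5\varepsilon+o(1).
\end{equation}
Finally, $g_n(0)=E_\omega^0[M_{k_1}]$. By \eqref{eq:first} and \eqref{eq:second},
$$\Em|g_n(0)-g(0)|\leq E^0|M_{k_1}-g(0)|\leq13\varepsilon+o(1).$$
Since $\varepsilon$ was arbitrary, the theorem follows.
\end{proof}

\section{A Counterexample in Higher Dimensions}\label{sec:example}

We now show that Theorem \ref{thm:plane} fails for $d\geq3$, even when (A1) and (A2) both hold and the environment is stationary and ergodic.

\begin{thm}\label{thm:example}
For each $d\geq3$ there is a stationary ergodic nearest-neighbor environment on $\Z^d$, with $\omega(x,y)\geq\frac1{4d}$ whenever $|x-y|=1$, that has the following properties.
\begin{enumerate}[(a)]
\item The annealed invariance principle holds for $W_n(t)=X_{nt}/\sqrt n$.
\item There is $c>0$ such that for every $\varepsilon>0$,
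$$\liminf_{n\to\infty}\Em\Big[\sup_{z\in\R^d}P_\omega^0\big(|X_n/\sqrt n-z|\leq\varepsilon\big)\Big]\geq c.$$
\end{enumerate}
In particular, there is no subsequence along which the quenched invariance principle holds in probability.
\end{thm}

The environment guides the walk through a sequence of straight tubes. The $i$th tube carries it a signed distance $\xi_i$, which is fixed by the environment, in a time whose order is the square of the typical distance. The $\xi_i$ are independent and symmetric under $\Pm$, and this produces the annealed limit. The tubes become thicker along the way, so that the walk escapes from them only finitely often. Bramson, Zeitouni and Zerner \cite{BZZ} used thickening neighborhoods of paths for a similar purpose in their counterexample to the directional 0--1 law. Here we must also control the shape of the path and the time spent along it.

We take $d=3$ until the end of the proof. Constants, including those in $O(\cdot)$, are absolute.

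\subsection{The environment}

Coordinates are indexed modulo $3$: for an integer $i$, we write $x^{(i)}$ for the coordinate of $x$ with index $i\bmod3$, and $e_i$ for the corresponding unit vector.

For $i\geq2$, let $s_i$ be the $i^{10}$th prime. These are distinct odd primes with $s_i\geq i^{10}$ and $s_i\sim10i^{10}\log i$. Let $\Gamma_2,\Gamma_3,\ldots$ be independent, with $\Gamma_i$ a uniformly chosen coset of $s_i\Z$ in $\Z$. Put
$$r_i(x):=\operatorname{dist}(x^{(i)},\Gamma_i).$$
Since $s_i$ is odd, the point of $\Gamma_i$ nearest to $x^{(i)}$ is unique. For $i\geq4$, define
$$\Lambda_i:=\{x:r_{i-2}(x)=r_{i-1}(x)=0\},\qquad\Tb_i:=\{x:r_{i-2}(x)\leq i,\ r_{i-1}(x)\leq i\}.$$
Thus $\Lambda_i$ is a periodic family of lines parallel to $e_i$, and $\Tb_i$ is a family of tubes around them. By the Borel--Cantelli lemma, almost surely each site lies in finitely many $\Tb_i$. The {\em index} of a site is the largest such $i$, or $0$ if there is none.

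At each step, the walk picks one of the three coordinates uniformly and changes it by $\pm1$. At a site of index $0$, the sign is fair. At a site $x$ of index $i\geq4$, it is chosen by the following {\em rule $i$}.
\begin{itemize}
\item Coordinate $j\in\{i-2,i-1\}$ moves toward the nearest point of $\Gamma_j$ with probability $\frac23$.
\item Coordinate $i$ moves toward the nearest point of $\Gamma_i$ with probability $\frac{Y+1}{2Y}$, where
$$Y=Y_i(x):=\tfrac12(s_i+3)-r_i(x)\geq2.$$
\end{itemize}
In both cases, a coordinate that already lies in the relevant coset gets a fair sign.

All transition probabilities are at least $\frac1{12}$. The sequence $(\Gamma_i)$ has the Haar distribution on $\prod_i\Z/s_i\Z$. By the Chinese remainder theorem, $\Z^3$ acts on this group by a dense set of translations, so the action is ergodic. The environment is a factor of this action, and hence is stationary and ergodic. From now on we include $(\Gamma_i)$ in the underlying probability space.

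\subsection{Itineraries}

For a fixed site $y$ and an integer $l\geq4$, the {\em itinerary from $(y,l)$} is the sequence
$$y_l=y,\qquad y_{i+1}=y_i+\xi_ie_i\quad(i\geq l),$$
where $\xi_i$ is the integer with $|\xi_i|<s_i/2$ and $y_i^{(i)}+\xi_i\in\Gamma_i$. The site $y_i$ is a function of $\Gamma_l,\ldots,\Gamma_{i-1}$. Consequently the $\xi_i$ are independent, and $\xi_i$ is uniform on the integers in $(-s_i/2,s_i/2)$. If $y\in\Lambda_l$, then $y_i\in\Lambda_i$ for all $i\geq l$.

Call the itinerary {\em clean} if for every $i\geq l$,
\begin{align}
&i^4\leq|\xi_i|\leq s_i/2-i^4,\label{eq:clean1}\\
&r_m(y_i)>m^4\quad\text{for all }m>i\text{ with }m\not\equiv i\pmod3.\label{eq:clean2}
\end{align}
This event depends only on $(\Gamma_m)_{m\geq l}$. Since $y_i$ is independent of $\Gamma_m$ for $m\geq i$, a union bound gives
\begin{equation}\label{eq:cleanprob}
\Pm(\text{the itinerary from $(y,l)$ is not clean})\leq C\sum_{i\geq l}\sum_{m\geq i}\frac{m^4}{s_m}=O(l^{-4}).
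\end{equation}

Condition \eqref{eq:clean2} keeps unwanted tubes away. If $j\geq i+2$, then one of the numbers $m\in\{j-2,j-1\}$ exceeds $i$ and is not congruent to $i$, and every site of $\Tb_j$ has $r_m\leq m+2$. So for a clean itinerary,
\begin{equation}\label{eq:away}
x\notin\bigcup_{j\geq i+2}\Tb_j\quad\text{whenever }|x^{(m)}-y_i^{(m)}|\leq2i^2\text{ for }m=i-2,\,i-1.
\end{equation}

Let $Q_i$ be the box of sites that differ from $y_i$ by at most $i^2$ in coordinate $i$ and by at most $i/4$ in the other two coordinates. For a walk started in $Q_i$, {\em passage $i$} is its trajectory up to the first time at which $r_i=0$. The passage is {\em successful} if it ends in $Q_{i+1}$, stays within distance $2s_i$ of $y_i$, and visits only sites that have index $i+1$ and $r_i\leq i+1$, or index $i$ and $r_i>i+1$. Let $\eta_i$ be its duration if it is successful, and $0$ otherwise.

\begin{lem}\label{lem:passage}
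Suppose that $l$ is large, $y\in\Lambda_l$, and the itinerary from $(y,l)$ is clean. For $i\geq l$ and $x\in Q_i$, passage $i$ is successful with $P_\omega^x$-probability $1-O(i^{-4})$, and
$$E_\omega^x[\eta_i]=|\xi_i|(s_i-|\xi_i|)+O(s_i^2/i^2),\qquad E_\omega^x[\eta_i^2]=O(s_i^4).$$
\end{lem}

\begin{proof}
Write $s=s_i$. Consider the auxiliary chain started at $x$ that uses rule $i+1$ when $r_i\leq i+1$ and rule $i$ otherwise. Every successful passage has the same probability for this chain as for the walk, so we may work with the auxiliary chain. Let $\eta$ be the first time at which it has $r_i=0$.

Coordinate $i$ of the chain is itself a Markov chain, and at each step it moves with probability $\frac13$. When $Y=Y_i\geq3$ and $r_i>i+1$, a move of this coordinate preserves $1/Y$ in mean and increases $Y^2$ by $3$ in mean. When $0<r_i\leq i+1$, it decreases $1/Y$ in mean. Hence from an initial value $Y_0$, the probability that $Y$ reaches $2$ before time $\eta$ is at most $2/Y_0$. In particular, the expected number of moves made with $Y=2$ is $O(1)$.

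In the region $r_i\leq i+1$, the distance $r_i$ has a fixed drift toward zero. The expected number of moves made there before time $\eta$ is therefore $O(i)$, and each of them changes $Y^2$ by $O(s)$. Optional stopping now gives
$$E[\eta]=\big(\tfrac12(s+3)\big)^2-Y_0^2+O(is).$$
This is $O(s^2)$ for every starting point, so the Markov property gives $E[\eta^2]=O(s^4)$. For $x\in Q_i$ we have $Y_0=s/2-|\xi_i|+O(i^2)$, and so
\begin{equation}\label{eq:mean}
E[\eta]=|\xi_i|(s-|\xi_i|)+O(i^2s).
\end{equation}

We claim that the following statements all hold with probability $1-O(i^{-4})$.
\begin{enumerate}[(i)]
\item $i^2\leq\eta\leq s^3$, and $Y$ does not reach $2$ before time $\eta$.
\item Before time $\eta$, at most $i^2$ steps are taken from sites with $r_i\leq i+1$. At most $i/8$ of these steps precede the last time $\eta'<\eta$ at which $r_i>i+1$.
\item $r_{i-1}\leq i$ up to time $\eta$, and $r_{i-1}\leq i/4$ at time $\eta$.
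\item $r_{i-2}\leq i$ up to time $\eta'$.
\end{enumerate}
Statement (i) follows from \eqref{eq:clean1}, Markov's inequality and the bound $2/Y_0$.

For (ii), each visit to $\{r_i\leq i+1\}$ reaches $r_i=0$ with probability at least $\frac12$. A visit that does not reach it has a duration with an exponential tail, uniformly in $i$. The total duration of such visits therefore also has an exponential tail. The final visit lasts longer than $i^2/2$ with probability $O(e^{-ci})$.

For (iii), $r_{i-1}$ starts at most $i/4$ and has a fixed drift toward zero under both rules. Except with probability $O(s^3e^{-ci})$, it reaches zero by time $i^2$ without exceeding $i$, and then stays at most $i/4$ until time $s^3$.

For (iv), $r_{i-2}$ also starts at most $i/4$. By (ii), it has the same drift at all but $i/8$ of the steps before time $\eta'$. For it to exceed $i$, some run of the remaining steps must have net displacement at least $i/2$ against the drift. The probability of such a run before time $s^3$ is $O(s^3e^{-ci})$. This proves the claim.

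When (i)--(iv) hold, \eqref{eq:away} shows that the chain avoids $\Tb_j$ for every $j\geq i+2$. It is in $\Tb_{i+1}$ when $r_i\leq i+1$, and in $\Tb_i\setminus\Tb_{i+1}$ otherwise. Because $Y$ never reaches $2$, coordinate $i$ ends at the point of $\Gamma_i$ nearest to $x^{(i)}$. By \eqref{eq:clean1}, that point is $y_{i+1}^{(i)}$. Coordinate $i-1$ ends within $i/4$ of that of $y_{i+1}$, and coordinate $i+1$ ends within $i+i^2$ of it. The passage is thus successful.

By the Cauchy--Schwarz inequality, unsuccessful passages contribute $O(s^2/i^2)$ to \eqref{eq:mean}. This gives the stated mean.
\end{proof}

Fix $l_0$ large enough for Lemma \ref{lem:passage}. For $l\geq l_0$ and $k\geq0$, let $G(y,l,k)$ be the event that $y\in\Lambda_l$, the itinerary from $(y,l)$ is clean, $X_k\in Q_l$, and from time $k$ the walk makes successful passages $l,l+1,l+2,\ldots$ one after another.

\begin{lem}\label{lem:entry}
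With $P^0$-probability $1$, at least one of the events $G(y,l,k)$ occurs.
\end{lem}

\begin{proof}
Let $G$ be the union of these events. For large $j$, let $\rho_j$ be the first time at which the walk is at a site of index at least $j$. This time is finite, because $\Tb_j$ is periodic and the environment is uniformly elliptic. Also $\rho_j\to\infty$ as $j\to\infty$. Let $l$ be the index of $X_{\rho_j}$, and let $y$ be the point of $\Lambda_l$ nearest to $X_{\rho_j}$.

We first show that the itinerary from $(y,l)$ is clean with probability $1-O(j^{-3})$. Fix a possible value $l'\geq j$ of $l$. Run a walk in the environment built only from the tubes $\Tb_i$ with $i<j$, and stop it on hitting $\Tb_j\cup\cdots\cup\Tb_{l'}$. Under the natural coupling, on $\{l=l'\}$ this stopped walk agrees with our walk up to time $\rho_j$. Its endpoint, and the nearest point of $\Lambda_{l'}$, are independent of $(\Gamma_m)_{m\geq l'}$. We may therefore apply \eqref{eq:cleanprob} and sum over $l'\geq j$.

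Suppose that the itinerary is clean. By \eqref{eq:clean1} and \eqref{eq:away}, every site of $\Tb_l$ within distance $2l^2$ of $y$ has index $l$. At such sites, $r_{l-2}$ and $r_{l-1}$ have a fixed drift toward zero, and their successive moves are independent. With probability bounded below uniformly in $l$, both remain at most $l$ during the next $l^2$ steps and are at most $l/4$ afterward. The walk is then in $Q_l$. By Lemma \ref{lem:passage}, all subsequent passages succeed with probability $1-O(l^{-3})$.

So there is $c>0$ such that, with probability tending to $1$ as $j\to\infty$, the conditional probability of $G$ given $(\Gamma_i)$ and $X_0,\ldots,X_{\rho_j}$ is at least $c$. By L\'evy's 0--1 law, this conditional probability converges to ${\bf 1}_G$. Hence $P^0(G)=1$.
\end{proof}

\subsection{The scaling limit}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Fix $(y,l,k)$ and let
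$$v_i:=\frac16\sum_{m=l}^{i-1}s_m^2.$$
Then $v_i$ has order $is_i^2$. On $G(y,l,k)$, let $\sigma_i$ be the time at which passage $i$ begins.

We apply the strong law for martingales to the variables $\eta_i$, setting them equal to zero after the first unsuccessful passage. This is justified by Lemma \ref{lem:passage} and the bound $\sum_{i>l}s_i^4/v_i^2<\infty$. It shows that almost surely on $G(y,l,k)$,
$$\sigma_i=\sum_{m=l}^{i-1}|\xi_m|(s_m-|\xi_m|)+o(v_i).$$
Under $P^0$, the summands are independent and bounded by $s_m^2$, with means asymptotic to $s_m^2/4-s_m^2/12=s_m^2/6$. A second application of the strong law gives
\begin{equation}\label{eq:clock}
\sigma_i/v_i\to1\quad\text{almost surely on }G(y,l,k).
\end{equation}

Let $Z_n$ be the polygonal path with $Z_n(v_i/n)=y_i/\sqrt n$ for $i\geq l$. Its three coordinates are independent. Since $s_{m+1}/s_m\to1$, each coordinate of $y_i$ has variance asymptotic to
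$$\frac13\sum_{m=l}^{i-1}\frac{s_m^2}{12}=\frac{v_i}6.$$
The summands $\xi_m$ are independent and centered, and those with $m\leq i$ are bounded by $s_i=o(\sqrt{v_i})$. The functional central limit theorem under Lindeberg's condition \cite{Prokhorov} shows that $Z_n$ converges in law to a Brownian motion $B$ with covariance $\frac16$ times the identity. Setting finitely many $\xi_m$ equal to zero changes $Z_n$ by $O(n^{-1/2})$. By Lemma \ref{lem:mixing}, the convergence therefore persists after conditioning on any event of positive probability.

On $G(y,l,k)$, the walk stays within $2s_i=o(\sqrt{v_i})$ of $y_i$ during $[\sigma_i,\sigma_{i+1}]$. Together with \eqref{eq:clock} and the tightness of $(Z_n)$, this shows that for every $T$,
\begin{equation}\label{eq:close}
{\bf 1}_{G(y,l,k)}\sup_{t\leq T}|W_n(t)-Z_n(t)|\to0\quad\text{in }P^0\text{-probability}.
\end{equation}
By Lemma \ref{lem:entry}, the probability space can be partitioned, up to a null set, into countably many events that are each contained in some $G(y,l,k)$. Conditionally on each part of positive probability, $W_n$ converges in law to $B$. This proves (a).

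For (b), choose $(y,l,k)$ with $c:=P^0(G(y,l,k))>0$. The point $Z_n(1)$ is a function of $(\Gamma_i)$, and given $(\Gamma_i)$ the walk has law $P_\omega^0$. By \eqref{eq:close},
$$\Em\Big[\sup_zP_\omega^0\big(|X_n/\sqrt n-z|\leq\varepsilon\big)\Big]\geq P^0\big(|W_n(1)-Z_n(1)|\leq\varepsilon\big)\geq c-o(1).$$
If the quenched law of $X_n/\sqrt n$ converged in probability to a non-degenerate Gaussian law along a subsequence, the left side would have limit superior $O(\varepsilon^3)$ along that subsequence. This is impossible for small $\varepsilon$.

Finally, let $d>3$. At each step, pick one of the $d$ coordinates uniformly. Use the rules above, applied to the projection on $\Z^3$, for the first three coordinates, and use fair signs for the others. This environment is stationary and ergodic, and its nearest-neighbor transition probabilities are at least $\frac1{4d}$. The first three coordinates perform the walk studied above, run on an independent clock of asymptotic rate $3/d$. The others perform an independent simple random walk on the complementary clock. Both (a) and (b) follow.
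\end{proof}

\subsection{Further remarks}

Theorem \ref{thm:plane} also holds for $d=1$ under (A1) or (A2). To see this, let each step be, with equal probabilities, a step of the given walk or a step of a simple random walk in a second coordinate. Then apply the theorem with diagonal matrices $D_n$. Thus, for stationary ergodic uniformly elliptic environments with bounded jumps, the annealed invariance principle always implies the quenched one in probability exactly when $d\leq2$.

The absence of centering is essential. Ballistic walks in one-dimensional i.i.d.\ environments can satisfy an annealed central limit theorem with a deterministic centering, while the quenched one requires a centering that depends on the environment \cite{Goldsheid}.

Theorem \ref{thm:plane} does not give almost sure convergence, and the examples in \cite{BBT1,BBT2} indicate that further assumptions are needed for that. The environment of Theorem \ref{thm:example}, for its part, has correlations of infinite range. We expect independence to remove both obstacles, but we have not proved this.

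\begin{conj}
For a uniformly elliptic i.i.d.\ environment with bounded jumps on $\Z^d$, the annealed invariance principle for $X_{nt}/\sqrt n$ implies that the quenched law converges to the same limit for almost every environment.
\end{conj}

\appendix

\section{Two Auxiliary Lemmas}

The first lemma was used in Step 3 of the proof of Theorem \ref{thm:plane}. Its proof relies on three standard properties of planar Brownian motion \cite{MP}: its range has zero area, it almost surely misses any given point other than its starting point, and it almost surely hits any given compact connected set with more than one point.

\begin{lem}\label{lem:BM}
Let $B$ be a planar Brownian motion with invertible covariance, and let $0\leq t_1<t_2<u$. Put $S=B([t_1,t_2])$ and $\tau=\inf\{t\geq u:B_t\in S\}$. Almost surely, the following hold.
\begin{enumerate}[(a)]
\item $u<\tau<\infty$.
\item $B_\tau\notin B([0,t_1]\cup[t_2,u])$.
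\item For every $\eta>0$ there are a compact interval $I\subset(\tau,\tau+\eta)$ and a number $\eta'\in(0,\eta)$ with the following property. If a continuous path is uniformly within $\eta'$ of $B$ on $I$, then its image lies in the annulus $\{\eta'<|z-B_\tau|<\eta\}$ and separates the two boundary circles.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the first and third properties above.

For (b), enumerate the points of $B_{t_1}+\mathbb Q^2$ outside $S$. Let $\nu$ be the sum of the hitting distributions of $S$ from these points, with weights $2^{-k}$. This measure has no atoms. By Harnack's inequality, the hitting distribution of $S$ from any point outside $S$ is absolutely continuous with respect to $\nu$.

Seen from $B_{t_1}$, the measure $\nu$ is a function of the increments of $B$ on $[t_1,t_2]$. These are independent of the increments after $t_2$ and of the time-reversed increments before $t_1$. Since Brownian motion misses given points, Fubini's theorem shows that $B([0,t_1]\cup[t_2,u])$ has $\nu$-measure zero almost surely. The Markov property at time $u$ gives (b).

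For (c), let $f:[1,2]\to\R^2$ be a polygonal path that visits
$$(-2,1),\quad(1,1),\quad(1,-1),\quad(-1,-1),\quad(-1,2)$$
in this order. Its first and last sides cross. Every continuous path uniformly within $\frac1{10}$ of $f$ lies in $\{\frac12<|z|<3\}$ and contains a closed curve that winds around the origin. Consider the events
$$\Big\{\big|2^k(B_{\tau+4^{-k}t}-B_\tau)-f(t)\big|<\tfrac1{20}\text{ for all }t\in[1,2]\Big\},\qquad k\geq1.$$
By the strong Markov property and scaling, they all have the same positive probability. So infinitely many of them occur with positive probability, and hence almost surely by Blumenthal's 0--1 law. Choose a large $k$ for which the event occurs, and take $I=[\tau+4^{-k},\tau+2\cdot4^{-k}]$ and $\eta'=2^{-k}/20$.
\end{proof}

The second lemma is a form of R\'enyi's mixing property \cite{Renyi}. It was used in the proof of Theorem \ref{thm:example}.

\begin{lem}\label{lem:mixing}
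Let $Z_n$ be random elements of $\mathcal C$ that are functions of a sequence $(\xi_i)_{i\geq l}$ and converge in law to $B$. Suppose that for each $m$ there are $Z_n'$, independent of $(\xi_l,\ldots,\xi_m)$, with $Z_n-Z_n'\to0$ in probability. Then $Z_n$ converges in law to $B$ conditionally on any event $G$ of positive probability.
\end{lem}

\begin{proof}
Let $F$ be bounded and uniformly continuous. If $H$ is a bounded function of finitely many $\xi_i$, then replacing $Z_n$ by $Z_n'$ shows that
$$E[F(Z_n)H]\to E[F(B)]\,E[H].$$
By approximation in $L^1$, the same holds for $H=P(G\mid\xi_l,\xi_{l+1},\ldots)$. For this $H$, the left side equals $E[F(Z_n);G]$ and $E[H]=P(G)$.
\end{proof}

\end{document}
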